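\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,paralist,anysize,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{Gr\"unbaum's equipartition problem for many hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $m$ absolutely continuous probability measures in $\R^n$ can be simultaneously cut into $2^k$ equal parts by $k$ mutually orthogonal hyperplanes, provided that $k\ge128$ and $n\ge 2^km/(k-10\log_2k)$.

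The inequality $n\ge(2^k-1)m/k$ is necessary even without orthogonality, while the previous upper bounds had order $2^km$. In particular, for one measure, which is the case of Gr\"unbaum's question, the least dimension is $(1+o(1))\,2^k/k$.

The proof combines Euler classes in Morava $E$-theory with a $2$-adic estimate for the coefficients of powers of the Dickson polynomial.
\end{abstract}

\maketitle

\section{Introduction}

\noindent In 1960 Gr\"unbaum \cite{Gru} asked whether every measure in $\R^n$ can be cut into $2^n$ equal parts by $n$ hyperplanes. The answer is now known in all dimensions:
\begin{compactitem}
\item it is positive for $n\le3$, by Hadwiger \cite{Had};
\item it is negative for $n\ge5$, by Avis \cite{Avis}, and for $n=4$, by Sober\'on \cite{Sob}.
\end{compactitem}

\noindent This leaves the question of how many hyperplanes can be used in $\R^n$. Repeated application of the ham sandwich theorem gives an equipartition by $k$ hyperplanes when $2^k\le2n$. The example of Avis excludes one when $2^k>kn+1$. So the largest guaranteed number of equal parts has order between $n$ and $n\log n$. We show that the order is $n\log n$, and that the hyperplanes can even be chosen mutually orthogonal.

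\subsection*{The Gr\"unbaum and Makeev problems}

By a \emph{measure} we mean an absolutely continuous probability measure. Affine hyperplanes $H_1,\ldots,H_k$ \emph{equipart} a measure if each of the $2^k$ orthants $H_1^\pm\cap\dots\cap H_k^\pm$ has measure $2^{-k}$.

Extending a theorem of Makeev \cite{Mak}, Blagojevi\'c and Karasev \cite{BK} introduced the set $\mathcal M$ of quadruples $(n,m,k,l)$ such that any $m$ measures in $\R^n$ admit $k$ hyperplanes, every $l$ of which equipart all the measures. The subset $\mathcal M^{orth}$ is defined by requiring the hyperplanes to be mutually orthogonal. We study the strongest requirement, $l=k$, and put
\[
\Delta(m,k)=\min\{n:(n,m,k,k)\in\mathcal M\},\qquad
\Delta^{orth}(m,k)=\min\{n:(n,m,k,k)\in\mathcal M^{orth}\}.
\]

\subsection*{Earlier bounds}

Measures concentrated near the moment curve give the lower bound of Avis \cite{Avis} and Ramos \cite{Ram}:
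\begin{equation}\label{eq:lower}
\Delta^{orth}(m,k)\ge\Delta(m,k)\ge\frac{(2^k-1)m}{k}.
\end{equation}
Ramos conjectured that $\Delta(m,k)$ is the least integer allowed by \eqref{eq:lower}. This is false: Sober\'on \cite{Sob} proved $\Delta(1,4)=5$, and Frick \cite{Fri} found counterexamples with $k=2$.

The general upper bound, due to Mani-Levitska, Vre\'cica and \v Zivaljevi\'c \cite{MVZ}, is
\[
\Delta(2^q+r,k)\le2^{q+k-1}+r\qquad\text{for }0\le r<2^q.
\]
The exact values for two hyperplanes in \cite{BFHZ1,BFHZ2}, together with the inequality $\Delta(m,k)\le\Delta(2m,k-1)$, give $\Delta(1,k)\le3\cdot2^{k-3}$ for $k\ge3$. Orthogonal hyperplanes are treated in \cite{BK,Sim,MSZ,Mus}, and \cite{RS} is a survey. As $k$ grows, all of these upper bounds exceed \eqref{eq:lower} by a factor of order at least $k$.

This factor cannot be removed by the $\Z_2^k$ index computations with $\F_2$ coefficients used in \cite{MVZ,BK}. For one measure the test polynomial there is the Dickson polynomial
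\[
\sum_{\pi\in\Sigma_k}x_{\pi(1)}x_{\pi(2)}^2\cdots x_{\pi(k)}^{2^{k-1}},
\]
and each of its monomials contains a variable to the power $2^{k-1}$. In effect, a single hyperplane has to solve half of the equations. To distribute the equations evenly we will use monomials whose coefficients are even, but are divisible only by a small power of $2$.

\section{Statement of main results}

Let $\Gamma=\F_2^k$, with standard basis $e_1,\ldots,e_k$, and let $D=2^k-1$. For $\chi\in\Gamma$ put
\[
\ell_\chi=\sum_{i:\,\chi_i=1}x_i\in\Z[x_1,\ldots,x_k],\qquad P=P_k=\prod_{\chi\ne0}\ell_\chi .
\]
Thus $P$ has degree $D$ and reduces modulo $2$ to the Dickson polynomial.

\subsection{Gr\"unbaum type results}

\begin{thm}\label{thm:main}
Let $m\ge1$ and $k\ge128$. Then
\[
n\ge\frac{2^km}{k-10\log_2k}\quad\Longrightarrow\quad(n,m,k,k)\in\mathcal M^{orth}.
\]
\end{thm}

\begin{cor}\label{cor:main}
\leavevmode
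\begin{compactenum}[\rm(a)]
\item As $k\to\infty$, both $\Delta(m,k)$ and $\Delta^{orth}(m,k)$ are equal to
\[
\frac{2^km}{k}\left(1+O\left(\frac{\log k}{k}\right)\right),
\]
uniformly in $m\ge1$. In particular, $\Delta(1,k)\sim2^k/k$.
\item Let $K(n)$ be the largest $k$ such that every measure in $\R^n$ is equiparted by some $k$ hyperplanes. Then
\[
K(n)=\big\lfloor\log_2n+\log_2\log_2n+o(1)\big\rfloor .
\]
The same formula holds for mutually orthogonal hyperplanes.
\end{compactenum}
\end{cor}

\begin{proof}
Part (a) is Theorem~\ref{thm:main} combined with \eqref{eq:lower}. For large $n$ the same two statements show that $K=K(n)$ satisfies
\[
\frac{2^K-1}{K}\le n<\frac{2^{K+1}}{K+1-10\log_2(K+1)} .
\]
Hence $K\sim\log_2n$. Taking logarithms gives $K-o(1)\le\log_2n+\log_2\log_2n\le K+1+o(1)$, which is (b).
\end{proof}

\begin{rem}
An equipartition by $k$ hyperplanes is also an equipartition by any $l$ of them, so Theorem~\ref{thm:main} gives $(n,m,k,l)\in\mathcal M^{orth}$ for all $l\le k$. We make no claim of sharpness for $l<k$. The constants are not optimized, and the exact value of $\Delta(1,k)$ for $k\ge5$ remains open.
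\end{rem}

\subsection{Borsuk--Ulam type results}

The group $G=\Z_2^k$ acts on $(S^n)^k$, each generator acting antipodally on its own factor. Let $U_k$ be the sum of the $2^k-1$ nontrivial one-dimensional real representations of $G$.

Call $k$ \emph{admissible} if it is a power of two (including $1$), or if it has a divisor $t<k$ which is a power of two and satisfies $2^t\ge k^2$. Consecutive admissible numbers near $k$ differ by $O(\log k)$.

\begin{thm}\label{thm:BU}
Let $k$ be admissible, $m\ge1$, and
\[
n\ge\frac{2^k}{k}\left(m+2200k^3+100k^2\log_2m\right).
\]
Then every continuous $G$-equivariant map $(S^n)^k\to U_k^{\oplus m}$ has a zero.
\end{thm}

\begin{rem}
What matters for Theorem~\ref{thm:main} is that the error term in the parentheses is polynomial in $k$. After $O(\log k)$ preliminary bisections, even one measure produces a multiplicity large enough to absorb it.
\end{rem}

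The topology reduces Theorem~\ref{thm:BU} to the following arithmetic statement. It says that a power of $P$ contains a nearly balanced monomial whose coefficient has small $2$-adic valuation.

\begin{thm}\label{thm:arith}
Let $k$ be admissible, and let $M\ge20k$ and $0\le d\le2^M$ be integers. Put
\[
s=10k^2M,\qquad a=\lceil(d+2s)D/k\rceil .
\]
Then $P^d\notin\langle x_1^a,\ldots,x_k^a,\,2^s\rangle$ in $\Z[x_1,\ldots,x_k]$.
\end{thm}

\begin{rem}
Several ideas in the proofs come from earlier work. Euler classes in complex oriented cohomology of a product of two projective spaces were used by Astey \cite{Ast} and Davis \cite{Dav} to prove nonimmersion theorems. Drinfeld's level structures \cite{Dri} entered topology through work such as \cite{HKR,Str}. That pole orders in $p$-adic de Rham cohomology can be reduced with only a logarithmic loss of precision was shown by Kedlaya \cite{Ked} and by Abbott, Kedlaya and Roe \cite{AKR}. We need a version of this for an arrangement that does not lift to characteristic zero, and we prove it in Section~\ref{sec:forms}. Theorem~\ref{thm:arith} may be viewed as a $2$-adic relative of the theorem of Duistermaat and van der Kallen \cite{DK} on constant terms of powers.
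\end{rem}

\section{Logarithmic forms on the binary arrangement}\label{sec:forms}

Fix $k,s\ge1$. Put $\Lambda=\Z/2^s$ and $B=\Lambda[x][P^{-1}]$, where $x=(x_1,\ldots,x_k)$. The ring $B$ is flat over $\Lambda$ and contains $\Lambda[x]$. Let $\Omega^\bullet$ be its de Rham complex over $\Lambda$, and let $\omega=\dlog x_1\wedge\dots\wedge\dlog x_k$.

Every $\ell_\chi$ with $\chi\ne0$ is invertible in the ring of iterated Laurent series $\Lambda((x_1))\cdots((x_k))$. Taking the constant term of the expansion defines a linear map $\CT:B\to\Lambda$, which extends the usual constant term of a Laurent polynomial. Since $\CT(x_i\,\partial g/\partial x_i)=0$, we have $\CT(g)=0$ whenever the form $g\omega$ is exact.

An \emph{exponent vector} is a family of integers $\alpha=(\alpha_\chi)_{\chi\ne0}$. A \emph{subspace} always means a nonzero linear subspace $V\subseteq\Gamma$. We write
\[
\ell^\alpha=\prod_{\chi\ne0}\ell_\chi^{\alpha_\chi},\qquad\alpha(V)=\sum_{\chi\in V\setminus0}\alpha_\chi .
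\]
The purpose of this section is to prove the following.

\begin{proposition}\label{prop:poles}
Let $\lambda,\nu$ be exponent vectors and let $L\ge0$ be an integer. Suppose that every subspace $V$ satisfies
\[
\nu(V)\ge\lambda(V)\qquad\text{or}\qquad sD-2^L\le\nu(V)<\lambda(V)\le0 .
\]
Then for every $g\in\ell^\nu\Lambda[x]$ there is $f\in\Lambda[x]$ such that
\[
2^{Lk(k+1)}\CT(g)=\CT\big(f\,x_1\cdots x_k\,\ell^\lambda P^{1-k-s}\big).
\]
\end{proposition}

\subsection{~}

Put $z=2/P\in B$ and $S=\Lambda[x][z]$. Since $z^s=0$, we have $S\subseteq P^{1-s}\Lambda[x]$.

A \emph{chain} is a set of subspaces that is totally ordered by inclusion. It may be empty, and it has at most $k$ elements. Let $\sigma$ be a chain and $Z$ an integer-valued function on subspaces. We define:
\begin{compactitem}
\item $\cK^0_\sigma(Z)\subseteq B$, the $S$-module generated by all $\ell^\alpha$ with $\alpha(V)\ge Z(V)$ for every $V\in\sigma$;
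\item $\cK^p_\sigma(Z)\subseteq\Omega^p$, the sum of the modules $\cK^0_\sigma(Z)\,\dlog\ell_{\chi_1}\wedge\dots\wedge\dlog\ell_{\chi_p}$;
\item $\cA_\sigma=\cK^0_\sigma(0)$, which is a subring of $B$.
\end{compactitem}
Because $x_i=\ell_{e_i}$, the module $\cK^p_\sigma(Z)$ is spanned over $\Lambda$ by the forms
\begin{equation}\label{eq:gen}
2^l\ell^\alpha\,\dlog\ell_{\chi_1}\wedge\dots\wedge\dlog\ell_{\chi_p},\qquad
0\le l<s,\quad\alpha(V)\ge Z(V)-l(|V|-1)\ \text{ for all }V\in\sigma .
\end{equation}
It follows that $\cK^\bullet_\sigma(Z)$ is a subcomplex of $\Omega^\bullet$.

These objects depend only on the linear forms $\ell_\chi$ modulo $2$. Indeed, let $\tilde\ell_\chi\equiv\ell_\chi\pmod2$ be other linear forms. Then $\tilde\ell_\chi/\ell_\chi\in1+z\Lambda[x]$, so this ratio is a unit of $S$. Also $dS\subseteq\sum_\chi S\,\dlog\ell_\chi$. Hence the ring, the ideal $zS$, and the modules built from the $\tilde\ell_\chi$ are contained in those built from the $\ell_\chi$. By symmetry they are equal.

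Given $\sigma$, choose a basis $\beta_1,\ldots,\beta_k$ of $\Gamma$ such that each member of $\sigma$ is spanned by an initial segment of it. Take $\ell_{\beta_1},\ldots,\ell_{\beta_k}$ as new coordinates, and replace each $\ell_\chi$ by the sum of distinct new coordinates that is congruent to it modulo $2$. By the previous paragraph, when we study a single chain we may therefore assume that it is \emph{standard}, meaning that its members are among the subspaces $V_r=\langle e_1,\ldots,e_r\rangle$.

\subsection{~}

We first lower the pole order along one subspace.

\begin{lem}\label{lem:local}
Let $V\in\sigma$. Suppose that $Z$ and $Z'$ agree on all other members of $\sigma$ and that $sD-2^L\le Z(V)\le Z'(V)\le0$. Then $2^L$ annihilates the cohomology of $\cK^\bullet_\sigma(Z)/\cK^\bullet_\sigma(Z')$.
\end{lem}

\begin{proof}
Assume that $\sigma$ is standard and $V=V_r$. Write $\chi=\chi'+\chi''$ with $\chi'\in V$ and $\chi''\in\langle e_{r+1},\ldots,e_k\rangle$. Then $\ell_\chi=\ell_{\chi'}+\ell_{\chi''}$. A member of $\sigma$ that contains $\chi$ also contains $\chi'$, so $\zeta_\chi=\ell_{\chi'}/\ell_\chi$ lies in $\cA_\sigma$.

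The substitution $x_i\mapsto(1+\varepsilon)x_i$ for $i\le r$ defines a map $\sum_{i\ge0}\varepsilon^i\Theta_i:\Omega^\bullet\to\Omega^\bullet[[\varepsilon]]$ that commutes with $d$. It sends $\ell_\chi$ to $\ell_\chi(1+\varepsilon\zeta_\chi)$. By \eqref{eq:gen}, each operator $\Theta_i$ therefore preserves $\cK^\bullet_\sigma(Z)$ and $\cK^\bullet_\sigma(Z')$. So does the contraction $\iota$ with the vector field $\sum_{i\le r}x_i\,\partial/\partial x_i$, because $\iota(\dlog\ell_\chi)=\zeta_\chi$. Cartan's formula reads $d\iota+\iota d=\Theta_1$.

Say that a form has \emph{weight} $w$ if the substitution multiplies it by $(1+\varepsilon)^w$. We claim that the quotient complex is spanned by forms with weights in $\{-2^L,\ldots,-1\}$.

Call $\chi$ \emph{mixed} if $\chi'\ne0$ and $\chi''\ne0$. For such $\chi$ put $\xi=\ell_{\chi'}/\ell_{\chi''}$, so that
\[
\ell_\chi=\ell_{\chi''}(1+\xi),\qquad
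\dlog\ell_\chi=\dlog\ell_{\chi''}+\frac{\xi}{1+\xi}\,(\dlog\ell_{\chi'}-\dlog\ell_{\chi''}).
\]
The vectors $\chi$ and $\chi''$ belong to the same members of $\sigma$. Hence $1+\xi$ is a unit of $\cA_\sigma$. Moreover, multiplying a generator \eqref{eq:gen} by $\xi$ raises $\alpha(V)$ by one and does not lower $\alpha$ on any member of $\sigma$. So a high enough power of $\xi$ maps $\cK^\bullet_\sigma(Z)$ into $\cK^\bullet_\sigma(Z')$, and in the quotient $(1+\xi)^{-1}$ can be replaced by a finite geometric series.

Thus the quotient is spanned by those generators \eqref{eq:gen} that involve no mixed $\chi$. Such a generator has weight $\alpha(V)\ge Z(V)-sD\ge-2^L$. If $\alpha(V)\ge0$, it lies in $\cK^\bullet_\sigma(Z')$. This proves the claim.

For $-2^L\le w\le-1$ the number $2^L/w$ is a $2$-adic integer. Newton interpolation at consecutive integers gives finitely many $2$-adic integers $c_i$ such that $\sum_ic_i\binom wi=2^L/w$ for all these $w$. Put $\Psi=\sum_ic_i\Theta_i$. Since $\Theta_i$ acts in weight $w$ as $\binom wi$, on the quotient complex we obtain
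\[
d(\Psi\iota)+(\Psi\iota)d=\Psi\Theta_1=2^L .\qedhere
\]
\end{proof}

\subsection{~}

Let $\cC$ be the finite set of all chains. Declare a subset of $\cC$ open if it is closed under passing to subchains. A sheaf on $\cC$ is the same thing as a family of stalks $\mathcal F_\sigma$ with compatible maps $\mathcal F_\tau\to\mathcal F_\sigma$ for $\sigma\subseteq\tau$. In this way the modules above form subsheaves $\cA$ and $\cK^p(Z)$ of the constant sheaves $B$ and $\Omega^p$. Every nonempty open set contains the empty chain, so constant sheaves on $\cC$ are flasque.

\begin{lem}\label{lem:acyclic}
We have $H^0(\cC;\cA)=S$ and $H^i(\cC;\cA)=0$ for $i>0$.
\end{lem}

\begin{proof}
Let $\sigma$ be standard. Introduce coordinates $y_1,\ldots,y_k$ by $x_i=y_iy_{i+1}\cdots y_k$. If $i$ is the largest index with $\chi_i=1$, then $u_\chi=\ell_\chi/x_i$ is a polynomial in $y$ with constant term $1$. We have
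\[
\ell^\alpha=\prod_ry_r^{\alpha(V_r)}\prod_{\chi\ne0}u_\chi^{\alpha_\chi}.
\]
Therefore $\cA_\sigma=\cO_\sigma[z]$, where
\[
\cO_\sigma=\Lambda[y]\,[\,u_\chi^{-1}:\chi\ne0\,]\,[\,y_r^{-1}:V_r\notin\sigma\,].
\]
The map $\cO_\sigma/2\cO_\sigma\to B/2B$ is injective, and $2=zP$. Hence $\cA_\sigma\cap2B=z\cA_\sigma$, and the sheaf $\bar\cA=\cA/z\cA$ has stalks $\cO_\sigma/2\cO_\sigma$. As $B$ is flat over $\Lambda$, multiplication by $z^l$ is an isomorphism $\bar\cA\cong z^l\cA/z^{l+1}\cA$ for $0\le l<s$. So it suffices to prove that $H^0(\cC;\bar\cA)=\F_2[x]$ and that the higher cohomology of $\bar\cA$ vanishes.

We use the wonderful model $Y$ of De Concini and Procesi \cite{DP} for the arrangement $\{P=0\}$ in the affine space $\mathbb A^k$ over $\F_2$, with the maximal building set. It has the following properties:
\begin{compactenum}[\rm(a)]
\item $Y$ is obtained from $\mathbb A^k$ by a sequence of blow-ups with smooth centers;
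\item the components $Y^V$ of the preimage of $\{P=0\}$ are indexed by the subspaces $V$, and several of them meet exactly when their indices form a chain;
\item the complement $Y_\sigma$ of the components $Y^V$ with $V\notin\sigma$ is the affine chart with coordinate ring $\cO_\sigma/2\cO_\sigma$.
\end{compactenum}
The map $Y\to\cC$ that sends a point to the set of $V$ for which it lies on $Y^V$ is continuous. The preimage of the smallest neighborhood of $\sigma$ is $Y_\sigma$. By (c), the direct image of the structure sheaf $\cO_Y$ is $\bar\cA$ and its higher direct images vanish. By (a),
\[
H^i(\cC;\bar\cA)=H^i(Y;\cO_Y)=H^i(\mathbb A^k;\cO_{\mathbb A^k}),
\]
which is $\F_2[x]$ for $i=0$ and zero for $i>0$.
\end{proof}

\subsection{~}

\begin{proof}[Proof of Proposition~\ref{prop:poles}]
Regard $\lambda$ as a function on subspaces and put $Z(V)=\min\{\nu(V),\lambda(V)\}$. The form $g\omega$ is a closed global section of $\cK^k(Z)$. It defines a class $\gamma$ in the hypercohomology group $\mathbb H^k(\cC;\cK^\bullet(Z))$.

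Let $\mathcal Q^\bullet=\cK^\bullet(Z)/\cK^\bullet(\lambda)$. On a given chain we can pass from $Z$ to $\lambda$ in at most $k$ steps, changing one value at a time, and Lemma~\ref{lem:local} applies to each step. So the cohomology sheaves of $\mathcal Q^\bullet$ are annihilated by $2^{Lk}$. The hypercohomology spectral sequence has $k+1$ terms in total degree $k$, so $2^{Lk(k+1)}$ annihilates $\mathbb H^k(\cC;\mathcal Q^\bullet)$. Consequently $2^{Lk(k+1)}\gamma$ is the image of a class in $\mathbb H^k(\cC;\cK^\bullet(\lambda))$.

Now put
\[
\mathcal L^p=\bigoplus_{i_1<\dots<i_p}\ell^\lambda P^{-p}\cA\;dx_{i_1}\wedge\dots\wedge dx_{i_p}.
\]
We have $\cK^0(\lambda)=\ell^\lambda\cA$ and $\dlog\ell_\chi\in\sum_iP^{-1}\Lambda[x]\,dx_i$. Hence $\mathcal L^\bullet$ is a complex, and $\cK^\bullet(\lambda)\subseteq\mathcal L^\bullet\subseteq\Omega^\bullet$. By Lemma~\ref{lem:acyclic} its terms are acyclic, and every class in $\mathbb H^k(\cC;\mathcal L^\bullet)$ is represented by a form in $\ell^\lambda P^{-k}S\,dx_1\wedge\dots\wedge dx_k$.

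Map all these classes to $\mathbb H^k(\cC;\Omega^\bullet)=H^k(\Omega^\bullet)$. Since $S\subseteq P^{1-s}\Lambda[x]$, we find $f\in\Lambda[x]$ for which the form
\[
\big(2^{Lk(k+1)}g-f\,x_1\cdots x_k\,\ell^\lambda P^{1-k-s}\big)\,\omega
\]
is exact. Taking constant terms finishes the proof.
\end{proof}

\section{Equivariant Morava $E$-theory of a product of spheres}\label{sec:E}

In this section $k\ge2$. Let $E$ be Morava $E$-theory of height $k$ for the Honda formal group over $\F_2$. It is an even periodic $E_\infty$ ring spectrum \cite{GH} with $E^0=\Z_2^\wedge[[u_1,\ldots,u_{k-1}]]$, where $\Z_2^\wedge$ is the ring of $2$-adic integers. By periodicity we place all Euler classes of complex bundles in degree zero.

We choose the orientation whose formal group law is obtained from the universal $2$-typical law by $v_i\mapsto u_i$ for $1\le i<k$, $v_k\mapsto1$, and $v_i\mapsto0$ for $i>k$. Give $u_i$ degree $1-2^i$ and give the formal variables degree $1$. Then this law is homogeneous of degree $1$, provided that degrees are counted modulo $D$.

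\subsection{~}

Let $T=(S^1)^k\supset G$, and let $W_1,\ldots,W_k$ be the coordinate representations of $T$. Then
\[
A=E^0(BT)=E^0[[x_1,\ldots,x_k]]
\]
is a regular local ring of dimension $2k$, where $x_i$ is the Euler class of $W_i$. For $\chi\in\Gamma$ let $x_\chi\in A$ be the Euler class of $W_\chi=\bigotimes_{\chi_i=1}W_i$. It is the formal sum of the corresponding $x_i$, and $x_0=0$.

Let $\mathfrak a\subset A$ be the ideal generated by the coefficients of the remainder of the $2$-series $[2](X)$ on division by $\prod_{\chi\in\Gamma}(X-x_\chi)$. Note that $[2](x_i)\in\mathfrak a$. The ring $R=A/\mathfrak a$ classifies Drinfeld level $2$ structures on the universal deformation. We use the following theorem \cite[Proposition~4.3]{Dri}, see also \cite[Section~7]{Str}:

\smallskip
\noindent\emph{The ring $R$ is a complete regular local ring of dimension $k$, and $x_1,\ldots,x_k$ generate its maximal ideal $\mathfrak m$.}
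\smallskip

\noindent (In \cite{Dri} the residue field is $\bar\F_2$. The statement over $\F_2$ follows by faithfully flat descent.)

\begin{lem}\label{lem:R}
\leavevmode
\begin{compactenum}[\rm(a)]
\item In $R$, the product $\prod_{\chi\ne0}x_\chi$ is a unit multiple of $2$.
\item $R\cong\Z_2^\wedge[[x]]/\langle2-F\rangle$, where $F=P+F_2+F_3+\cdots$ and $F_b\in\Z[x]$ is homogeneous of degree $bD$.
\end{compactenum}
\end{lem}

\begin{proof}
Over $R$ we have $[2](X)=Q(X)\prod_\chi(X-x_\chi)$. Modulo $\mathfrak m$ the left side is $X^{2^k}$ times a unit, so $Q$ is a unit. Comparing the coefficients of $X$ gives (a).

The residue field is $\F_2$, and $x_\chi\equiv\ell_\chi(x)$ modulo $\mathfrak m^2$. Hence $2-P(x)\in\mathfrak m^{D+1}$. The graded ring associated with $\mathfrak m$ is $\F_2[x]$, so every element of $R$ is uniquely a convergent sum of distinct monomials in $x_1,\ldots,x_k$. The ideal $\mathfrak a$ is homogeneous for the grading modulo $D$, so $R$ inherits this grading, and $2-P(x)$ has degree zero. By uniqueness, the expansion of $2-P(x)$ contains only monomials of degrees $2D,3D,\ldots$. This defines $F$. The resulting surjection $\Z_2^\wedge[[x]]/\langle2-F\rangle\to R$ is a map between regular local rings of dimension $k$, so it is an isomorphism.
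\end{proof}

\subsection{~}

The next lemma takes the place of the Fadell--Husseini index computation for a product of spheres.

\begin{lem}\label{lem:index}
For every $a\ge1$, the kernel of the map $A\to E^0\big(ET\times_G(S^{2a-1})^k\big)$ is contained in $J=\mathfrak a+\langle x_1^a,\ldots,x_k^a\rangle$.
\end{lem}

\begin{proof}
For a $T$-space $X$ let $\mathbf A_X$ be the spectrum of maps from $(ET\times_TX)_+$ to $E$. It is a module over the $E_\infty$ ring $\mathbf A=\mathbf A_{pt}$, which is even and has $\pi_0\mathbf A=A$. For a complex representation $W$ of $T$, the Thom isomorphism gives the Gysin cofiber sequence of $\mathbf A$-modules
\begin{equation}\label{eq:gysin}
\mathbf A_X\xrightarrow{\ e(W)\ }\mathbf A_X\longrightarrow\mathbf A_{X\times S(W)} .
\end{equation}

Since $A$ and $R$ are regular, $J$ is generated by a regular sequence $\phi_1,\ldots,\phi_{2k}$. Let $\mathbf M$ be the tensor product over $\mathbf A$ of the cofibers $\mathbf A/\phi_i$. Then $\pi_0\mathbf M=A/J$; see \cite[Chapter~V]{EKMM}.

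Each $\phi_i$ is a nonzero element of the domain $A$, so $\pi_1(\mathbf A/\phi_i)=0$. It follows that the homotopy class of a module endomorphism of $\mathbf A/\phi_i$ is determined by the image of $1$. In particular, multiplication by $\phi_i$ on $\mathbf A/\phi_i$ is null-homotopic. Hence every element of $J$ acts null-homotopically on $\mathbf M$. Tensoring \eqref{eq:gysin} with $\mathbf M$ now shows that
\[
\pi_0(\mathbf M\otimes_{\mathbf A}\mathbf A_X)\longrightarrow\pi_0(\mathbf M\otimes_{\mathbf A}\mathbf A_{X\times S(W)})
\]
is injective whenever $e(W)\in J$.

Starting from a point, apply this to the representations $W_i^{\otimes2}$ and $W_i^{\oplus a}$ for $i=1,\ldots,k$. Their Euler classes $[2](x_i)$ and $x_i^a$ lie in $J$. We arrive at $X=T/G\times(S^{2a-1})^k$, for which $ET\times_TX=ET\times_G(S^{2a-1})^k$. The map $A/J\to\pi_0(\mathbf M\otimes_{\mathbf A}\mathbf A_X)$ is injective, and its composition with $A\to A/J$ factors through $\pi_0\mathbf A_X$. The lemma follows.
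\end{proof}

\subsection{~}

It remains to pass from $R$ to integer polynomials.

\begin{lem}\label{lem:transfer}
Let $a,j,s\ge1$. If $2^j\in\langle x_1^a,\ldots,x_k^a\rangle$ in $R$, then $P^{j+3s}\in\langle x_1^a,\ldots,x_k^a,\,2^s\rangle$ in $\Z[x]$.
\end{lem}

\begin{proof}
Let $I=\langle x_1^a,\ldots,x_k^a\rangle$. By Lemma~\ref{lem:R}(b), $2^j\equiv(2-F)Q$ modulo $I$ for some $Q\in\Z_2^\wedge[[x]]$. Therefore, in the power series
\[
\frac{2^j}{2-F}=\sum_{b\ge0}2^{j-b-1}F^b\in\mathbb Q[[x]],
\]
every monomial outside $I$ has a $2$-adically integral coefficient. Put $i=j+s-1$. The homogeneous part of degree $iD$ of this series is $2^{-s}H$, where
\[
H=\sum_{l=0}^{i}2^l\,[F^{i-l}]_{iD}
\]
and the brackets denote the homogeneous part of the indicated degree. So $H\in I+\langle2^s\rangle$.

The polynomial $[F^{i-l}]_{iD}$ is a sum of products of $i-l$ homogeneous parts of $F$. In each product at most $l$ factors differ from $P$. Hence $[F^{i-l}]_{iD}\in P^{i-2l}\Z[x]$, and for $l=0$ it equals $P^i$. In the ring $B$ of Section~\ref{sec:forms} we thus have
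\[
H=P^i(1+2P^{-2}g)\qquad\text{with }g\in\Lambda[x][2P^{-2}].
\]
Since $2P^{-2}$ is nilpotent, the inverse of $1+2P^{-2}g$ lies in $\Lambda[x][2P^{-2}]\subseteq P^{2-2s}\Lambda[x]$. So $P^{i+2s-2}$ is a multiple of $H$ in $\Lambda[x]$. Finally, $i+2s-2\le j+3s$.
\end{proof}

\section{Proof of Borsuk--Ulam type results}

We will use that $M\ge20k$ and $s=10k^2M$ imply
\begin{equation}\label{eq:size}
2k\,2^ks\le2^M .
\end{equation}
This holds because $M\le2^{M/2}$ and $20k^32^k\le2^{10k}\le2^{M/2}$.

\subsection{Proof of Theorem~\ref{thm:arith}}

The proof is by induction on the admissible number $k$. For $k=1$ we have $P=x_1$ and $a>d$, so there is nothing to prove. For $k>1$ we apply Proposition~\ref{prop:poles} to a Laurent polynomial $g$ built from the solution in fewer variables.

\smallskip
\noindent\emph{The blocks.} If $k$ is a power of two, put $t=k/2$. Otherwise take $t$ from the definition of admissibility. In both cases $t$ is admissible, $t$ divides $k$, and $t\le k/2$. For integers $c\ge0$ and $q\ge1$ we have
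\begin{equation}\label{eq:margin}
q2^c<k\quad\Longrightarrow\quad k(2^{t-c}-1)-q(2^t-1)\ge1 .
\end{equation}
Indeed, the expression equals $2^{t-c}(k-q2^c)-k+q$, so it suffices to see that its first term is at least $k$. If $k$ is a power of two, then $k-q2^c\ge2^c$ and $2^t\ge2t=k$. Otherwise $2^{t-c}\ge k^2/2^c>k$.

Put $s'=10t^2M\le s/4$. Apply the induction hypothesis for $t$, with the same $M$ and with the exponent $2^M$. It gives a monomial $x_1^{\beta_1}\cdots x_t^{\beta_t}$ whose coefficient in $P_t^{2^M}$ is not divisible by $2^{s'}$, and which satisfies
\begin{equation}\label{eq:beta}
\beta_i<(2^M+2s')(2^t-1)/t\qquad\text{for all }i .
\end{equation}
Split the $k$ variables into $k/t$ blocks $x^{(j)}$ of size $t$, and write $\Gamma=\bigoplus_j\Gamma_j$ accordingly. The Laurent polynomial
\[
g_0(x)=\prod_{j=1}^{k/t}\frac{P_t(x^{(j)})^{2^M}}{(x^{(j)})^\beta}
\]
has a constant term of $2$-adic valuation less than $(k/t)s'\le5k^2M$.

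\smallskip
\noindent\emph{The polynomial $g$.} Put
\[
d'=d+k+s-1,\qquad N=2^{M+k+1},\qquad\delta=(2^{k-1},\ldots,2,1).
\]
Then $d'\le d+2s\le2^{M+1}$ by \eqref{eq:size}, so $d'D\le N$ and $a\ge d'D/k$. Define
\[
g=\frac{P^{d'}}{x^{d'\delta}}\cdot g_0(x_1^N,\ldots,x_k^N).
\]
The lexicographically leading monomial of $P$ is $x^\delta$, with coefficient $1$. So the first factor of $g$ has constant term $1$. All exponents occurring in that factor have absolute value at most $d'2^{k-1}<N$. Hence $g$ and $g_0$ have the same constant term.

From now on we work modulo $2^s$. Since $P_t(x^N)\equiv P_t(x)^N\pmod2$, the binomial theorem shows that $P_t(x^N)^{2^M}$ is divisible by $P_t(x)^{N(2^M-s)}$ in $\Lambda[x]$. Therefore $g\in\ell^\nu\Lambda[x]$, where the exponent vector $\nu$ is defined by
\[
\ell^\nu=\frac{P^{d'}}{x^{d'\delta}}\prod_{j=1}^{k/t}\left(\frac{P_t(x^{(j)})^{2^M-s}}{(x^{(j)})^\beta}\right)^{N}.
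\]
Define $\lambda$ by $\ell^\lambda=P^{d'}/(x_1\cdots x_k)^a$, and put $L=3M$.

\smallskip
\noindent\emph{The hypothesis of Proposition~\ref{prop:poles}.} Let $V$ be a subspace of codimension $c$ that contains exactly $q$ of the vectors $e_1,\ldots,e_k$. Then
\[
\lambda(V)=d'(|V|-1)-qa,\qquad
\nu(V)=d'(|V|-1)-d'\sum_{e_i\in V}\delta_i+N\tau ,
\]
where
\[
\tau=(2^M-s)\sum_j\big(|V\cap\Gamma_j|-1\big)-\sum_{e_i\in V}\beta_i
\]
and the sequence $\beta$ is extended with period $t$.

We have $\sum_{i=1}^k\delta_i=D$ and $\sum_{i=1}^k\beta_i=(k/t)2^M(2^t-1)\le2^{M+k}$. So for every $V$,
\[
\nu(V)\ge-N-N2^{M+k}\ge-2^{2M+2k+2}\ge sD-2^L .
\]
It remains to check that $\nu(V)\ge\lambda(V)$ whenever $\lambda(V)>0$.

If $q=0$, then $\tau\ge0$ and the inequality is clear. Let $q\ge1$ and $\lambda(V)>0$. Since $a\ge d'D/k$, we get $k(2^{k-c}-1)>q(2^k-1)$, and this forces $q2^c<k$. Each intersection $V\cap\Gamma_j$ has at least $2^{t-c}$ elements. Using \eqref{eq:beta}, \eqref{eq:margin} and \eqref{eq:size} in turn, we obtain
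\[
t\tau\ge k(2^M-s)(2^{t-c}-1)-q(2^M+2s')(2^t-1)\ge2^M-k2^t(s+2s')>0 .
\]
So $\tau\ge1$, and $\nu(V)\ge d'(|V|-1)-d'D+N\ge\lambda(V)$.

\smallskip
\noindent\emph{Conclusion.} Proposition~\ref{prop:poles} gives $f\in\Lambda[x]$ such that
\[
2^{3Mk(k+1)}\CT(g)=\CT\big(fP^d/(x_1\cdots x_k)^{a-1}\big)\qquad\text{in }\Z/2^s .
\]
The left side is the reduction of an integer of valuation less than $3Mk(k+1)+5k^2M<s$, so it is not zero. Thus $(x_1\cdots x_k)^{a-1}$ occurs in $fP^d$ with a nonzero coefficient in $\Z/2^s$. This would be impossible if $P^d$ belonged to $\langle x_1^a,\ldots,x_k^a,2^s\rangle$. \qed

\subsection{Proof of Theorem~\ref{thm:BU}}

For $k=1$ the statement follows from the Borsuk--Ulam theorem. Let $k\ge2$ and put
\[
j=\lceil m/2\rceil,\qquad M=20k+\lceil\log_2m\rceil,\qquad s=10k^2M,\qquad a=\lceil(j+5s)D/k\rceil .
\]
Then $j+3s\le2^M$ by \eqref{eq:size}. Also
\[
2a-1\le\frac{2^k}{k}(m+2+10s)\le\frac{2^k}{k}\left(m+2200k^3+100k^2\log_2m\right)\le n .
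\]

Suppose that there is an equivariant map $(S^n)^k\to U_k^{\oplus m}$ without zeros. Restrict it to $(S^{2a-1})^k$, and embed its target in $U_k^{\oplus2j}$, which is the restriction to $G$ of the representation $W=\bigoplus_{\chi\ne0}W_\chi^{\oplus j}$. We obtain a nowhere vanishing section of the bundle associated with $W$ over $ET\times_G(S^{2a-1})^k$. So its Euler class $\prod_{\chi\ne0}x_\chi^j$ vanishes on this space.

By Lemmas~\ref{lem:index} and~\ref{lem:R}(a), $2^j\in\langle x_1^a,\ldots,x_k^a\rangle$ in $R$. By Lemma~\ref{lem:transfer}, $P^{j+3s}\in\langle x_1^a,\ldots,x_k^a,2^s\rangle$. This contradicts Theorem~\ref{thm:arith} with $d=j+3s$. \qed

\section{Proof of Gr\"unbaum type results}

\subsection{The test functions}

We use the standard configuration space $(S^n)^k$, as in \cite{MVZ,BK}. For $v=(v',v'')\in S^n\subset\R^n\times\R$ and $y\in\R^n$ put $\epsilon_v(y)=\operatorname{sign}(\langle v',y\rangle+v'')$. Let $\mu_1,\ldots,\mu_m$ be measures in $\R^n$. Consider the functions on $(S^n)^k$
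\begin{align*}
f_{p,I}(v_1,\ldots,v_k)&=\int\prod_{i\in I}\epsilon_{v_i}\,d\mu_p,&&1\le p\le m,\quad\emptyset\ne I\subseteq\{1,\ldots,k\},\\
o_I(v_1,\ldots,v_k)&=\langle v_i',v_j'\rangle,&&I=\{i,j\},\quad i<j .
\end{align*}
They are continuous, by dominated convergence and the absolute continuity of the measures. A function with index $I$ depends only on the $v_i$ with $i\in I$, and it is odd in each of them.

Suppose that all these functions vanish at $(v_1,\ldots,v_k)$. The equation $f_{1,\{i\}}=0$ forces $v_i'\ne0$, so $v_i$ defines an affine hyperplane. The equations $o_I=0$ say that these hyperplanes are mutually orthogonal. By Fourier inversion on $\Z_2^k$, the equations $f_{p,I}=0$ say that they equipart every $\mu_p$. It is therefore enough to find a common zero.

\subsection{Proof of Theorem~\ref{thm:main}}

Let $t$ be the least power of two with $t\ge2\log_2k$, so that $t<4\log_2k$. Let $r$ be the largest multiple of $t$ that does not exceed $k-\lceil4\log_2k\rceil-12$, and put $h=k-r$. Then
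\[
2^h\ge2^{12}k^4,\qquad r>k-8\log_2k-12 .
\]
Since $k\ge128$, the last inequality gives $r\ge2t$ and $r-1\ge k-10\log_2k$. As $2^t\ge r^2$, the number $r$ is admissible. The assumption on $n$ implies
\begin{equation}\label{eq:n}
n\ge\frac{2^km}{r-1}\ge\frac{2^r}{r}\cdot2^hm\left(1+\frac1k\right).
\end{equation}

We choose $v_1,\ldots,v_h$ one at a time. When $v_1,\ldots,v_{i-1}$ are fixed, the test functions with $\max I=i$ are odd functions of $v_i\in S^n$. There are $2^{i-1}m+i-1\le2^hm\le n$ of them, so by the Borsuk--Ulam theorem they have a common zero. After $h$ steps, all test functions with $I\subseteq\{1,\ldots,h\}$ vanish.

The remaining $r$ vectors are chosen simultaneously. With $v_1,\ldots,v_h$ fixed, each remaining test function is a function on $(S^n)^r$. It transforms under $\Z_2^r$ by the nontrivial character corresponding to the set $I\cap\{h+1,\ldots,k\}$. Each such character occurs $2^hm$ times among the $f_{p,I}$ and at most $h$ times among the $o_I$. After adding zero components, we obtain an equivariant map
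\[
(S^n)^r\longrightarrow U_r^{\oplus m'},\qquad m'=2^hm+h .
\]
We have $\log_2m'\le h+1+\log_2m\le km$. Therefore
\[
m'+2200r^3+100r^2\log_2m'\le2^hm+2301k^3m\le2^hm\left(1+\frac1k\right).
\]
By \eqref{eq:n}, Theorem~\ref{thm:BU} applies to this map and gives a zero. Together with $v_1,\ldots,v_h$ it is a common zero of all test functions. \qed

\end{document}
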